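\documentclass{siamltex}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Singularities of the equivariant harmonic map heat flow in dimensions three to six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We analyze finite time blow up for the corotational harmonic map heat flow into $S^d$, $3\le d\le 6$, on a ball or on $\R^d$, for data of arbitrary size. For each $n\ge1$ there is, up to sign, exactly one shrinker that crosses the equator $n$ times. It is nondegenerate and has $n-1$ unstable modes besides time translation. Every blow up is of type I and converges to one of these shrinkers. The first shrinker is the profile for an open and dense subset of the data that blow up. After such a blow up the flow has a locally unique equivariant continuation, which is immediately smooth. The proofs need no computer assistance. They also cover higher equivariance classes and the equivariant Yang--Mills heat flow in dimensions $5\le d\le9$, where the generic profile is Weinkove's soliton.
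\end{abstract}

\begin{keywords}
Harmonic map heat flow, Yang--Mills heat flow, self-similar blow up, generic singularities, weighted maximum principle.
\end{keywords}

\section{Introduction}
Let $\Omega$ be $\R^d$ or the unit ball in $\R^d$. The harmonic map heat flow (HMHF) for maps $\Phi(\cdot,t):\Omega\to S^d$ is the gradient flow of the Dirichlet energy,
\[
 \partial_t\Phi=\Delta\Phi+|\nabla\Phi|^2\Phi,\qquad \Phi(\cdot,0)=\Phi_0,
\]
with fixed boundary values if $\Omega$ is the ball. For $d\ge3$ the problem is energy supercritical and smooth solutions can blow up in finite time \cite{CG}. Struwe's monotonicity formula \cite{Struwe} relates the singularities to backward self-similar solutions, called \emph{shrinkers}.

We consider \emph{corotational} maps $\Phi(x,t)=(\frac{x}{r}\sin u(r,t),\cos u(r,t))$, $r=|x|$. For these the flow reduces to
\begin{equation}\label{corot}
 u_t=u_{rr}+\frac{d-1}{r}u_r-(d-1)\frac{\sin(2u)}{2r^2},\qquad u(0,t)=0 .
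\end{equation}
The nature of the blow up depends on $d$. For $d=2$ a harmonic sphere bubbles off, cf.\ \cite{JL,Kim}. For $d\ge7$ there are no shrinkers and every blow up is faster than self-similar \cite{BW}. For $3\le d\le6$ Fan \cite{Fan} constructed infinitely many shrinkers, see also \cite{Gastel}. Biernat and Bizo\'n \cite{BB} studied this range, with $S^d$ as the domain, by numerical and asymptotic methods. Their work leads to the following conjectural picture. Blow up is self-similar, and the $n$th shrinker has $n-1$ genuine unstable modes. The first shrinker is the generic profile, and the continuation beyond generic blow up is unique.

The rigorous results on this picture that we know are local. Biernat and Donninger \cite{BD} constructed a spectrally stable shrinker for $d=3$ by a computer-assisted argument, and its nonlinear stability under small perturbations is proved in \cite{BDS}. The cases $d=4,5,6$ are treated in \cite{AKS}, again with computer assistance, and perturbed targets in \cite{Witt}. The situation is similar for the equivariant Yang--Mills heat flow in dimensions $5\le d\le 9$. There Weinkove \cite{Wein} found an explicit shrinker, whose local stability is proved in \cite{DS,GS}. For singular initial data, such as those left by a blow up, uniqueness can fail even within the corotational class \cite{GR,GGM}.

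In this paper we prove the conjectured picture on $\Omega$, for both flows and without smallness assumptions. We determine all equivariant shrinkers and the number of their unstable modes (Theorem~\ref{thmshr}). We show that every blow up converges to one of them (Theorem~\ref{thmrate}), that the first one is generic (Theorem~\ref{thmgen}), and that the flow continues uniquely after a generic blow up (Theorem~\ref{thmcont}). To our knowledge these statements are new, apart from the existence of the shrinkers and the local results just mentioned.

One step of our proof draws on the stability analysis of Nguyen and Reusken \cite{NR} for a discretization of \eqref{corot} with $d=2$. They write the nonlinear term as $\frac{\sin 2u}{2u}\cdot\frac{u}{r^2}$ and regard the first factor as a given coefficient. They then divide by a positive supersolution $r^\alpha$ of the resulting linear operator and apply a maximum principle. We use this device at the poles of the target, for the regularity of the continuation. The main point, however, is a comparison argument of similar form at the \emph{equator}. There the distance $|u-\frac\pi2|$ solves the frozen equation, and since $\frac{\sin 2h}{2h}$ decreases in $|h|\le\frac\pi2$, it is a strict supersolution of the linearized equation. With this weight in place of $r^\alpha$ we obtain the spectral information, the uniqueness of the shrinkers and the uniqueness of the continuation.

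Other ingredients are borrowed as well. Comparison of a solution with its own linearization is classical for sublinear equations, cf.\ \cite{CI,BO}. The zero number arguments that exclude fast blow up and count exceptional members of a monotone family follow ideas of Matano and Merle \cite{MM04,MM11} for the equation $u_t=\Delta u+|u|^{p-1}u$.

Section~\ref{secproblem} contains the problem formulation. In Section~\ref{secstab} we collect maximum principle estimates. The shrinkers are classified in Section~\ref{secshr}. The rate and profile of an arbitrary blow up are determined in Section~\ref{secrate}. Genericity is treated in Section~\ref{secgen} and continuation in Section~\ref{seccont}.

\section{A class of equivariant heat flow problems}\label{secproblem}
Let $I=(0,1]$ or $I=(0,\infty)$, and $\Delta_m:=\partial_{rr}+\frac{m-1}{r}\partial_r$ with an integer $m\ge3$. We study
\begin{equation}\label{PDE}
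 u_t=\Delta_m u-\frac{f(u)}{r^2}\quad\text{for } r\in I,\qquad u(0,t)=0,\qquad u(\cdot,0)=u_0,
\end{equation}
with $u(1,t)=u_0(1)$ if $I=(0,1]$. The function $f$ and two numbers $\gamma$, $b$ are given by one of the following cases:
\begin{align*}
 \text{(HM)}\quad & m=d, && f(u)=\tfrac12k(k+d-2)\sin 2u, && \gamma=k\in\mathbb N, && b=\tfrac\pi2,\\
 \text{(YM)}\quad & m=d-2, && f(u)=m\,u(u-1)(u-2), && \gamma=2, && b=1.
\end{align*}
Case (HM) with $k=1$ is \eqref{corot}. For $k>1$ the map $x/r$ is replaced by an eigenmap of degree $k$, cf.\ \cite{Gastel}. Case (YM) is the $SO(d)$-equivariant Yang--Mills heat flow, cf.\ \cite{Wein,DS}.

We call $0$ and $2b$ the poles and $b$ the equator. The differential equation is invariant under $u\mapsto 2b-u$, and in case (HM) also under $u\mapsto-u$. A sign $\pm$ below always means $+$ in case (YM). In both cases $f'(0)=\gamma(\gamma+m-2)$, and $G(u):=\int_0^uf$ is nonnegative and vanishes at the poles. At the equator we factorize
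\[
 f(b+h)=-g(h)h,\qquad g(h)=k(k+d-2)\frac{\sin 2h}{2h}\quad\text{or}\quad g(h)=m(1-h^2).
\]
The function $g$ is even and satisfies
\begin{equation}\label{gmon}
 g'<0\ \text{ on }(0,b],\qquad g(b)=0.
\end{equation}

\begin{assumption}\label{ass}\rm
Throughout the paper $4g(0)>(m-2)^2$. For \eqref{corot} this means $3\le d\le6$, and in case (YM) it means $5\le d\le9$.
\end{assumption}

Let $X$ be the space of bounded continuous functions $u$ on $I$ for which $r^{-\gamma}u$ extends continuously to $r=0$, with norm $\|u\|_\infty+\|r^{-\gamma}u\|_\infty$. The function $V:=r^{-\gamma}u$ solves
\begin{equation}\label{Veq}
 V_t=\Delta_{m+2\gamma}V+\frac{1}{r^2}\Big(f'(0)-\frac{f(u)}{u}\Big)V .
\end{equation}
This is a radial heat equation in $\R^{m+2\gamma}$ whose nonlinear term is smooth in $(r^2,V)$. We call a solution $u$ \emph{regular} if $V$ is a classical solution also at the origin.

We use the following standard facts. For $u_0\in X$ there is a unique regular solution on a maximal interval $[0,T)$. On compact subintervals it depends continuously on $u_0$, for $t>0$ locally with all derivatives of $V$. The comparison principle holds. Comparison with constants gives $|u|\le K_0:=\|u_0\|_\infty+\pi$. We write
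\[
 M(t):=\|r^{-\gamma}u(\cdot,t)\|_\infty,\qquad A(t):=V(0,t).
\]
If $T<\infty$, then $M$ is unbounded. By scaling and interior estimates, every bounded solution of the differential equation in $r>0$ satisfies
\begin{equation}\label{interior}
 r|u_r|+r^2|u_t|\le C_1\qquad\text{for } 0<r\le\min\{\sqrt t,\tfrac12\},
\end{equation}
where $C_1$ depends only on a bound for $|u|$. Away from $r=0$ the solution extends smoothly to $t=T$.

We need two stationary solutions.

\begin{lemma}\label{lemsteady}
{\rm (i)} The regular stationary solution $Q$ with $r^{-\gamma}Q\to1$ for $r\downarrow0$ satisfies $0<Q<2b$ on $(0,\infty)$, and $Q-b$ changes sign infinitely often.

{\rm (ii)} There is an increasing stationary solution $S<0$ on an interval $(r_0,\infty)$, $r_0\ge0$, with $S(r)\to-\infty$ for $r\downarrow r_0$ and $S(\infty)=0$.
\end{lemma}

\begin{proof}
With $x=\ln r$ the equation is $u_{xx}+(m-2)u_x=f(u)$. Along nonconstant solutions $\frac12u_x^2-G(u)$ is strictly decreasing. For $Q$ this quantity tends to $0$ as $x\to-\infty$. Hence $Q$ stays in $(0,2b)$ and converges to the equilibrium $b$, which is a focus by Assumption~\ref{ass}.

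For $S$ we take the negative branch of the stable manifold of the saddle $0$. On it $\frac12S_x^2-G(S)>0$. Since $G\ge0$, the derivative $S_x$ is positive, and bounded away from zero as $x$ decreases. Thus $S\to-\infty$ at the left end of its interval of existence.
\end{proof}

\section{Stability estimates}\label{secstab}
The next lemma is the continuous form of the diagonal scaling argument in \cite[Section 3]{NR}. No bound on the coefficient $c$ is required.

\begin{lemma}\label{lemMP}
Let $D\subset(0,\infty)\times(t_1,t_2)$ be open and $\cP:=\partial_t-\Delta_m-c(r,t)$. Let $z,P\in C^{2,1}(D)$, $P>0$, satisfy $\cP z\le0\le\cP P$ wherever $z>0$. If $D$ is unbounded, assume that $z/P$ and $rP_r/P$ are bounded. If $K\ge0$ and $\limsup z/P\le K$ at all points of $\partial D$ with $t<t_2$, then $z\le KP$ in $D$.
\end{lemma}

\begin{proof}
Where $\zeta:=z/P$ is positive we have $\zeta_t\le\Delta_m\zeta+2(P_r/P)\zeta_r$. Hence, for $\varepsilon>0$ and $t_3<t_2$, the function $\zeta-\varepsilon e^{t}$ cannot attain a maximum larger than $K$ in $D\cap\{t\le t_3\}$. For unbounded $D$ we use $\zeta-\varepsilon e^{Ct}(1+r^2)$ with $C$ large. Now let $\varepsilon\downarrow0$.
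\end{proof}

The weight $r^\gamma$ gives a lower bound for the blow up rate.

\begin{lemma}\label{lemlower}
If $T<\infty$, then $M(t)\ge c\,(T-t)^{-\gamma/2}$ with $c>0$. In case {\rm (YM)} we have $A(t)\ge-M(0)$.
\end{lemma}

\begin{proof}
For $|u|\le K_0$ we have $|f'(0)-f(u)/u|\le C|u|^{2/\gamma}$. The coefficient in \eqref{Veq} is therefore bounded by $CM^{2/\gamma}$, and the maximum principle yields
\[
 M(t')\le M(t)\exp\Big(C\int_t^{t'}M^{2/\gamma}\Big),\qquad t<t'<T.
\]
So $M$ needs at least the time $cM(t)^{-2/\gamma}$ to reach $2M(t)$, which proves the first claim. In case (YM) the coefficient in \eqref{Veq} is negative where $u<0$. This proves the second claim.
\end{proof}

We recall the zero number theorem of Angenent \cite{Ang} and its radial version due to Chen and Pol\'a\v cik \cite{CP}.

\begin{lemma}\label{lemzero}
Let $w\not\equiv0$ be a classical solution of $w_t=\Delta_Nw+c(r,t)w$ on $[\rho_1,\rho_2]\times(t_1,t_2)$, with $N\in\mathbb N$ and $c$ continuous. If $\rho_1=0$, this means a radial solution on a ball in $\R^N$. At each end point $\rho_i>0$ let $w(\rho_i,\cdot)$ vanish identically or nowhere. Then the number of zeros of $w(\cdot,t)$ is finite and nonincreasing in $t$. It drops strictly across each time at which there is a multiple zero, and a zero at $r=0$ is multiple.
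\end{lemma}

The lemma applies to $u\mp b$ on $(0,\rho_2]$, because on compact time intervals these functions have no zeros near $r=0$. We also use the backward uniqueness theorem of \cite{ESS}: a bounded smooth function with $|z_t-\Delta z|\le C|z|$ on $\{|x|>1\}\times[t_1,T]$ that vanishes for $t=T$ vanishes on this whole set.

\begin{lemma}\label{lemcons}
{\rm (i)} Two regular solutions on $[0,\infty)\times\R$ with the same function $A$ coincide.

{\rm (ii)} Let $T<\infty$. Then $A$ is monotone near $T$, and for some $\rho>0$ the number of zeros of $u(\cdot,t)\mp b$ in $(0,\rho)$ stays bounded for $t\uparrow T$.
\end{lemma}

\begin{proof}
(i) The difference $w$ of the two functions $V$ solves a linear equation and $w(0,\cdot)\equiv0$. If $w(\rho,t_0)\neq0$, then Lemma~\ref{lemzero} applies on $[0,\rho]$ for $t$ near $t_0$. The finite number of zeros would drop at every such time, which is impossible.

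(ii) Let $z$ be one of the functions $u_t$, $u\mp b$. Each solves a linear equation whose coefficient is bounded for $r\ge1$. We claim that for some $\rho$ the function $z(\rho,\cdot)$ vanishes identically or nowhere near $t=T$. For $I=(0,1]$ we take $\rho=1$. For $I=(0,\infty)$ it suffices that $z(\cdot,T)\not\equiv0$ on $(1,\infty)$. If this fails, then $z=0$ for $r>1$, $t\ge T/2$ by \cite{ESS}, and then for all $r$ by Lemma~\ref{lemzero}. This contradicts $T<\infty$ or $u(0,t)=0$, respectively.

Lemma~\ref{lemzero} now bounds the number of zeros of $u\mp b$. Applied to $V_t$, it shows that $A'(t)=V_t(0,t)$ has only finitely many zeros near $T$.
\end{proof}

\section{Classification of shrinkers}\label{secshr}
The function $W(r/\sqrt{T-t})$ solves the differential equation in \eqref{PDE} if and only if
\begin{equation}\label{ODE}
 (\omega W')'=\omega\,\frac{f(W)}{y^2},\qquad \omega(y):=y^{m-1}e^{-y^2/4}.
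\end{equation}
Let $W_a$ be the regular solution with $y^{-\gamma}W_a\to a$ for $y\downarrow0$. The function $y^{-\gamma}W_a$ depends smoothly on $(y,a)$. A \emph{shrinker} is a solution $W_a$, $a\ne0$, that exists and is bounded on $(0,\infty)$.

It suffices to consider $a>0$. Indeed, in case (HM) we have $W_{-a}=-W_a$. In case (YM) with $a<0$ the function $\omega W_a'$ is negative and decreasing, so $W_a$ is unbounded. With $\varphi=\varphi_a:=W_a-b$, equation \eqref{ODE} takes the factorized form
\begin{equation}\label{frozen}
 (\omega\varphi')'=-\omega\,\frac{g(\varphi)}{y^2}\,\varphi .
\end{equation}
Let $Y(a)\in(0,\infty]$ be the first $y>0$ with $|\varphi_a(y)|=b$, and let $\nu(a)$ be the number of zeros of $\varphi_a$ in $(0,Y(a))$. These zeros are simple. As long as $\varphi_a$ is negative, $\omega\varphi_a'$ is positive and increasing. Hence $\nu(a)\ge1$.

If $Y=Y(a)<\infty$, then $W_a$ is not a shrinker. To see this, note that $H:=\frac12(yW_a')^2-G(W_a)$ satisfies
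\[
 H(0)=0,\qquad yH'=\kappa\,(yW_a')^2,\qquad \kappa(y):=\tfrac12y^2-m+2 .
\]
By uniqueness for \eqref{ODE} we have $W_a'(Y)\neq0$, so $H(Y)>0$ and thus $\kappa(Y)>0$. It follows that $(yW_a')^2\ge2H(Y)$ for $y\ge Y$, and $W_a$ is unbounded. The shrinkers with $a>0$ are therefore exactly the solutions with $Y(a)=\infty$.

The function $q=q_a:=y\varphi'/\varphi$ satisfies
\begin{equation}\label{riccati}
 yq'=\kappa q-q^2-g(\varphi).
\end{equation}
We fix $y_0$ by $\kappa(y_0)=3+g(0)$.

\begin{lemma}\label{lemescape}
Let $y_0\le y_1<Y(a)$. If $q(y_1)\ge1$ or $\varphi(y_1)=0$, then $Y(a)<\infty$ and $\varphi$ has no zero in $(y_1,Y(a))$. If $q(y_1)\le-1$, then $Y(a)<\infty$ and $\varphi$ has exactly one zero in $(y_1,Y(a))$.
\end{lemma}

\begin{proof}
On $(0,Y(a))$ we have $0\le g(\varphi)\le g(0)$. For $y\ge y_0$ and $q=1$ the right hand side of \eqref{riccati} is positive. So $q\ge1$ persists, and $|\varphi|$ grows at least linearly until it reaches $b$. Just after a zero of $\varphi$ we have $q\ge1$. If $q\le-1$, then $yq'\le-q^2$. In that case $|\varphi|$ decreases and $q\to-\infty$ at a finite point, which is a zero of $\varphi$.
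\end{proof}

Now let $W=W_a$ be a shrinker and $n:=\nu(a)$. By Lemma~\ref{lemescape}, $n$ is finite and $|q|<1$ on $[y_0,\infty)$. Beyond the last zero of $\varphi$ the function $\omega\varphi'$ is monotone, and its limit is $0$ because $\varphi$ is bounded. Integrating \eqref{frozen} we get
\[
 \omega(y)|\varphi|'(y)=\int_y^\infty\omega(x)\,x^{-2}g(\varphi(x))|\varphi(x)|\,dx>0,\qquad y\ge y_0.
\]
Thus $|\varphi|$ is increasing there, and $|\varphi|'\le Cy^{-3}(b-|\varphi|)$. Hence $\ln(b-|\varphi|)$ has a finite limit, and
\begin{equation}\label{limit}
 0<|\varphi(\infty)|<b .
\end{equation}

The linearization of \eqref{ODE} at $W$ is
\[
 \cL v:=\frac1\omega(\omega v')'-\frac{f'(W)}{y^2}v .
\]
We take its Friedrichs realization in $L^2(\omega\,dy)$. After conjugation with $y^\gamma$ this is the radial Ornstein--Uhlenbeck operator in $\R^{m+2\gamma}$ plus a bounded potential. Its spectrum thus consists of simple eigenvalues $\mu_1>\mu_2>\dots$, and the $j$th eigenfunction has $j-1$ zeros in $(0,\infty)$.

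We compare the three functions $v:=\partial_aW_a$, $\psi:=yW'$ and $\varphi$. From \eqref{ODE} and $-f'(W)=g(\varphi)+\varphi g'(\varphi)$ we obtain
\begin{equation}\label{three}
 \cL v=0,\qquad \cL\psi=\psi,\qquad \cL\varphi=-\frac{p}{y^2}\varphi,\quad p:=-\varphi g'(\varphi).
\end{equation}
By \eqref{gmon} we have $p>0$ wherever $\varphi\ne0$. So $|\varphi|$ is a strict supersolution between its zeros, and we use it as a weight. Note that $\psi=q\varphi$ is bounded and hence an eigenfunction. It corresponds to a shift of the blow up time.

\begin{lemma}\label{lemkey}
Let $W$ be a shrinker with $a>0$ and $\nu(a)=n$. Then $W'$ has exactly $n-1$ zeros in $(0,\infty)$ and $\mu_n=1>0>\mu_{n+1}$. The quotient $z:=v/\varphi$ satisfies $z<0$ and $z'<0$ for all large $y$.
\end{lemma}

\begin{proof}
Let $J:=\omega(v'\varphi-v\varphi')=\omega\varphi^2z'$. By \eqref{three},
\begin{equation}\label{wronski}
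 J'=\omega\,\frac{p}{y^2}\,v\varphi,\qquad J(0)=0 .
\end{equation}
Let $\alpha<\beta$ be consecutive zeros of $v$, where $\alpha=0$ is allowed. Then $\varphi$ vanishes somewhere in $(\alpha,\beta)$. Otherwise we may assume $v,\varphi>0$ there, and $J(\alpha)\ge0\ge J(\beta)$ contradicts \eqref{wronski}. Hence $v$ has at most $n$ zeros in $(0,\infty)$. If it has exactly $n$, then its last zero lies beyond the last zero of $\varphi$.

Next let $\chi$ be an eigenfunction with eigenvalue $\mu>0$ and $(\alpha,\beta)$ one of its nodal intervals. We claim that $v$ vanishes in $(\alpha,\beta)$. If not, we may assume $v,\chi>0$ there. Then $\tilde J:=\omega(\chi'v-\chi v')$ satisfies $\tilde J(\alpha)\ge0$ and $\tilde J'=\mu\omega\chi v>0$. For $\beta<\infty$ this contradicts $\tilde J(\beta)\le0$. For $\beta=\infty$ we get $(v/\chi)'\le-c/(\omega\chi^2)$ for large $y$. Since $\omega\chi^2$ is integrable, its reciprocal is not, and $v$ becomes negative. This proves the claim.

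By Rolle's theorem $\psi$ has at least $n-1$ zeros. The two counts together show that $\psi$ has exactly $n-1$ zeros, that $v$ has exactly $n$ zeros, and that $\mu_n=1$, $\mu_{n+1}\le0$.

Near $y=0$ we have $z<0$, and both $v$ and $\varphi$ change sign $n$ times. So $z<0$ beyond the last zero $\eta$ of $v$, and $J(\eta)<0$. By \eqref{wronski} we have $J\le J(\eta)$ on $[\eta,\infty)$, that is, $z'\le-c/\omega$. With \eqref{limit} this gives $v\notin L^2(\omega\,dy)$. Every regular solution of $\cL w=0$ is a multiple of $v$, so $0$ is not an eigenvalue.
\end{proof}

The sign of $z$ determines how $\nu$ changes at a shrinker.

\begin{lemma}\label{lemjump}
Let $Y(a_*)=\infty$ and $\nu(a_*)=n$. For $a\ne a_*$ close to $a_*$ we have $Y(a)<\infty$. Moreover $\nu(a)=n$ if $a<a_*$, and $\nu(a)=n+1$ if $a>a_*$.
\end{lemma}

\begin{proof}
Write $\varphi_*,q_*$ for the functions belonging to $a_*$. Fix $y_1\ge y_0$ with $z(y_1)<0$, $z'(y_1)<0$. For $a$ close to $a_*$ we have $Y(a)>y_1$ and $|q_a(y_1)|<1$, and $\varphi_a$ has $n$ zeros in $(0,y_1)$. Put $\xi:=\ln(\varphi_a/\varphi_*)$ and $\delta:=q_a-q_*$. At $a=a_*$ we have $\partial_a\xi=z$ and $\partial_a\delta=yz'$. So $\xi(y_1)$ and $\delta(y_1)$ both have the sign of $a_*-a$.

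Let $[y_1,y_2)$ be the maximal interval on which $y<Y(a)$ and $|q_a|<1$. There \eqref{riccati} gives
\[
 y\xi'=\delta,\qquad y\delta'=(\kappa-q_a-q_*)\,\delta+g(\varphi_*)-g(\varphi_a).
\]
The factor in front of $\delta$ is at least $1$, and by \eqref{gmon} the difference $g(\varphi_*)-g(\varphi_a)$ has the sign of $\xi$. Hence $\xi$ and $\delta$ keep their common sign and $|\delta|$ grows at least linearly. Since $|\delta|<2$, we get $y_2<\infty$.

If $a<a_*$, then $q_a>q_*>-1$, so $y_2=Y(a)$ or $q_a(y_2)=1$. If $a>a_*$, then $|\varphi_a|<|\varphi_*|<b$ and $q_a<q_*<1$, so $q_a(y_2)=-1$. Lemma~\ref{lemescape} completes the proof.
\end{proof}

\begin{theorem}\label{thmshr}
There is a sequence $0<a_1<a_2<\dots\to\infty$ such that the shrinkers are exactly the functions $\pm F_n$, $F_n:=W_{a_n}$. The shrinker $F_n$ takes values in $(0,2b)$, crosses the equator exactly $n$ times and has a limit $F_n(\infty)\in(0,2b)\setminus\{b\}$. We have $F_1'>0$ on $(0,\infty)$. The eigenvalues of the linearization at $F_n$ satisfy
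\[
 \mu_1>\dots>\mu_n=1>0>\mu_{n+1}.
\]
\end{theorem}

\begin{proof}
If $Y(a)<\infty$, then $\varphi_a'(Y(a))\ne0$. Thus $Y$ is finite and $\nu$ is constant near $a$. With Lemma~\ref{lemjump} we see that $\{a>0: Y(a)=\infty\}$ is closed and discrete in $(0,\infty)$. At each of its points $\nu$ is left continuous and jumps up by one.

For small $a>0$ we have $\varphi_a<0$ on $[0,y_0]$. Lemma~\ref{lemescape}, applied at the first zero, gives $Y(a)<\infty$ and $\nu(a)=1$. For $a\to\infty$ the functions $r^{-\gamma}W_a(a^{-1/\gamma}r)$ converge locally uniformly to $r^{-\gamma}Q(r)$. By Lemma~\ref{lemsteady}, $\nu(a)\to\infty$. So for each $n\ge1$ there is exactly one $a_n$ with $Y(a_n)=\infty$ and $\nu(a_n)=n$. The other statements follow from \eqref{limit} and Lemma~\ref{lemkey}.
\end{proof}

\begin{remark}\rm
In case (YM) Weinkove's soliton \cite{Wein} is $y^2/(\alpha y^2+\beta)$ with $\alpha=\sqrt{m/8}$ and $\beta=3m-(2m+8)\alpha$. It crosses the equator once and therefore equals $F_1$. By Theorem~\ref{thmshr}, $\pm F_1$ are the only shrinkers without an unstable mode other than time translation. In particular they are the stable shrinkers of \cite{BD,AKS}.
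\end{remark}

The proof of Lemma~\ref{lemjump} also yields a barrier, which is used in Sections~\ref{secgen} and~\ref{seccont}.

\begin{lemma}\label{lemB}
There is a regular solution $B$ of \eqref{ODE} on a finite interval $[0,Y_B]$ with $B>0$ on $(0,Y_B)$, $B(Y_B)=0$ and
\[
 b<b_*:=\max B<F_1(\infty).
\]
\end{lemma}

\begin{proof}
Take $B=W_a$ and $Y_B=Y(a)$ with $a$ slightly larger than $a_1$, and $y_1,y_2$ as in the proof of Lemma~\ref{lemjump}. On $[0,y_1]$ the function $B$ is close to $F_1\le F_1(y_1)<F_1(\infty)$. On $[y_1,y_2]$ we have $b<B<F_1$. On $[y_2,Y_B]$ it decreases to $0$, by the proof of Lemma~\ref{lemescape}.
\end{proof}

\section{Blow up rate and profile}\label{secrate}
We first exclude blow up that is faster than self-similar.

\begin{lemma}\label{lemtypeI}
If $T<\infty$, then $M(t)\le C(T-t)^{-\gamma/2}$.
\end{lemma}

\begin{proof}
Assume that $(T-t_j')M(t_j')^{2/\gamma}\to\infty$ along a sequence $t_j'\to T$. Let $I_j$ be the interval with center $t_j'$ and length $T-t_j'$. Let $t_j$ maximize ${\rm dist}(t,\partial I_j)M(t)^{2/\gamma}$ over $I_j$, and put $d_j:={\rm dist}(t_j,\partial I_j)$, $\lambda_j:=M(t_j)^{-1/\gamma}$. Then $d_j/\lambda_j^2\to\infty$, and $M(t)\le2^{\gamma/2}M(t_j)$ for $|t-t_j|\le d_j/2$.

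By parabolic estimates for \eqref{Veq}, a subsequence of $u(\lambda_jr,t_j+\lambda_j^2\tau)$ converges to a regular solution $U$ on $[0,\infty)\times\R$ with $|U|\le\min\{K_0,2^{\gamma/2}r^\gamma\}$. The supremum that defines $M(t_j)$ is attained at a point with $(r/\lambda_j)^\gamma\le K_0$. Hence $U\not\equiv0$.

Let $A_U(\tau)$ be the value of $r^{-\gamma}U$ at $r=0$. This function is bounded, and it is monotone by Lemma~\ref{lemcons}(ii). Let $a$ be its limit for $\tau\to+\infty$ or for $\tau\to-\infty$. In case (YM) we have $a\ge0$ by Lemma~\ref{lemlower}. A sequence of time translates of $U$ converges to a regular solution with $A\equiv a$. By Lemma~\ref{lemcons}(i) this solution is ${\rm sign}(a)\,Q(|a|^{1/\gamma}r)$. If $a\neq0$, it crosses $b$ or $-b$ infinitely often. Any finite number of these crossings is inherited by $u$ at points close to $(0,T)$, which contradicts Lemma~\ref{lemcons}(ii).

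So both limits of the monotone function $A_U$ vanish. Then $A_U\equiv0$, and Lemma~\ref{lemcons}(i) gives $U\equiv0$, a contradiction.
\end{proof}

\begin{theorem}\label{thmrate}
Let $u_0\in X$ and $T<\infty$. There is a unique shrinker $F=\pm F_n$ such that
\begin{equation}\label{conv}
 y^{-\gamma}u\big(y\sqrt{T-t},t\big)\to y^{-\gamma}F(y)\qquad\text{for } t\uparrow T,
\end{equation}
uniformly in $y$ and in $C^2_{\rm loc}([0,\infty))$. Furthermore, $\lim_{r\downarrow0}u(r,T)=F(\infty)$.
\end{theorem}

\begin{proof}
Let $\sigma:=-\ln(T-t)$ and $W(y,\sigma):=u(y\sqrt{T-t},t)$. Then
\[
 W_\sigma=\frac1\omega(\omega W_y)_y-\frac{f(W)}{y^2}.
\]
We use the weighted energy of \cite{GK,Struwe}. With $L(\sigma):=e^{\sigma/2}\min\{\sqrt{T/2},\frac12\}$ let
\[
 E(\sigma):=\int_0^{L(\sigma)}\Big(\frac12W_y^2+\frac{G(W)}{y^2}\Big)\omega\,dy .
\]
For large $\sigma$ and $y\le L$, estimate \eqref{interior} gives $|W_y|\le C/y$ and $|W_\sigma|\le C(1+y^{-2})$. Since $m\ge3$, the function $E$ is bounded. Integration by parts yields
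\[
 E'=-\int_0^LW_\sigma^2\,\omega\,dy+O\big(L^me^{-L^2/4}\big).
\]
Hence $W_\sigma^2\omega$ is integrable over $\{y<L(\sigma),\ \sigma\ge\sigma_0\}$.

By Lemma~\ref{lemtypeI} the function $y^{-\gamma}W$ is bounded, so its translates in $\sigma$ are precompact in $C^{2,1}_{\rm loc}$. Each limit for $\sigma\to\infty$ is independent of $\sigma$ and thus corresponds to a bounded regular solution of \eqref{ODE}. Because $y^{-\gamma}|W|\le K_0y^{-\gamma}$, the convergence is uniform in $y$. By Lemma~\ref{lemlower} the limit is not zero, so it is a shrinker. The limit points of the continuous function $(T-t)^{\gamma/2}A(t)$ form an interval, which by Theorem~\ref{thmshr} is contained in $\{\pm a_n: n\ge1\}$. It is therefore a single point, and \eqref{conv} follows.

Finally, \eqref{interior} gives $|u(r,T)-u(r,T-r^2/y^2)|\le C_1/y^2$ for fixed $y$ and small $r$. We let $r\downarrow0$, use \eqref{conv}, and then let $y\to\infty$.
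\end{proof}

We call $F$ the \emph{profile} of the blow up. For the HMHF, \eqref{conv} and \eqref{interior} give the type I bound $|\nabla\Phi|^2\le C/(T-t)$. The restriction on the dimension is sharp for \eqref{corot} and in case (YM), since there are no shrinkers for $d\ge7$ and $d\ge10$, respectively \cite{BW}. On $I=(0,\infty)$ every shrinker occurs as a profile, as the choice $u_0=F$ shows.

\section{Generic blow up}\label{secgen}
Let $\mathcal B\subset X$ be the set of data with $T<\infty$, and $\mathcal B_1\subset\mathcal B$ the set of data with profile $\pm F_1$.

\begin{lemma}\label{lemopen}
The set $\mathcal B_1$ is open in $X$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $u$ has profile $F_1$. Take $B$ from Lemma~\ref{lemB}, choose $y_3$ with $F_1(y_3)>b_*$, and put $\eta:=F_1(y_3)-b$. On $[0,y_3]$ we have $F_1(y)\ge cy^\gamma$, whereas $B(y)\le Cy^\gamma$. So for small $\theta>0$,
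\[
 y^{-\gamma}\big(F_1(y)-B(\theta y)\big)>0\qquad\text{on }[0,Y_B/\theta].
\]
Fix $K\ge\max\{y_3,Y_B/\theta\}$ with $C_1(\theta K)^{-2}<\eta/2$. Here $C_1$ is a constant for which \eqref{interior} holds for all data within distance $1$ of $u_0$.

For $t_1<T$ put $\ell:=\sqrt{T-t_1}$, $\rho:=K\ell$ and $T':=t_1+\ell^2/\theta^2$. We choose $t_1$ close to $T$ and then $\tilde u_0$ close to $u_0$. Let $\tilde u$ be the corresponding solution and $\tilde T>t_1$ its maximal time. By \eqref{conv} and $F_1'>0$, the function $\tilde u(\cdot,t_1)$ is nonnegative on $[0,\rho]$, crosses $b$ exactly once there, and satisfies
\[
 \tilde u(\rho,t_1)>b+\eta/2,\qquad \tilde u(r,t_1)\ge B(\theta r/\ell)\quad\text{for } r\le Y_B\ell/\theta .
\]

Let $t_1\le t<\min\{\tilde T,T'\}$. By \eqref{interior} and the choice of $K$ we have $\tilde u(\rho,t)>b$. Hence $\tilde u\ge0$ on $[0,\rho]$, and by Lemma~\ref{lemzero} the function $\tilde u-b$ has at most one zero there. Since $B(Y_B)=0$, comparison gives
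\[
 \tilde u(r,t)\ge B\big(r/\sqrt{T'-t}\big)\qquad\text{for } r\le Y_B\sqrt{T'-t}.
\]
This forces $\tilde T\le T'$. The profile of $\tilde u$ is nonnegative and crosses $b$ at most once. So it is $F_1$.
\end{proof}

Let $(u_0^s)$, with $s$ in an interval, be an \emph{increasing family} in $X$. By this we mean that $u_0^s\le u_0^{s'}$ and $u_0^s\neq u_0^{s'}$ for $s<s'$. We denote the solutions by $u^s$ and their maximal times by $T_s$. We call $s$ \emph{exceptional} if $u_0^s\in\mathcal B\setminus\mathcal B_1$.

\begin{lemma}\label{lemstrict}
If $u^s$ blows up with a positive profile and $s<s'$, then $T_{s'}<T_s$.
\end{lemma}

\begin{proof}
By \eqref{conv} we have $A^s(t)\to+\infty$, so comparison gives $T_{s'}\le T_s$. Assume $T_{s'}=T_s=:T$. By the strong maximum principle, $r^{-\gamma}(u^{s'}-u^s)$ is positive on $[0,\frac12]\times\{\frac T2\}$ and on $\{\frac12\}\times[\frac T2,T]$. For small $\delta>0$ the inequality $u^s(r,t+\delta)\le u^{s'}(r,t)$ therefore holds on the parabolic boundary of $[0,\frac12]\times[\frac T2,T-\delta)$, and hence in this set. Then $A^s$ is bounded above, a contradiction.
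\end{proof}

\begin{theorem}\label{thmgen}
The set $\mathcal B_1$ is open in $X$ and dense in $\mathcal B$. An increasing family has at most countably many exceptional parameters. If $I=(0,1]$ and the family is continuous in $X$, then each compact parameter interval contains only finitely many of them.
\end{theorem}

\begin{proof}
By symmetry it suffices to count exceptional parameters with a positive profile. Let $s$ be one of them, with profile $F_n$, $n\ge2$, and let $0\le t_0<T_s$. Choose $y^+<y^-$ with $F_n(y^+)>b>F_n(y^-)$, and put $r^\pm(t):=y^\pm\sqrt{T_s-t}$. For some $t_1\in(t_0,T_s)$ we have
\[
 u^s(r^+(t),t)>b>u^s(r^-(t),t)\qquad\text{for } t_1\le t<T_s .
\]

We extend these two curves backward to the time $t_0$. Let $\Sigma:=I\times[t_0,t_1]$. A component of $\{u^s\neq b\}$ in $\Sigma$ that stays away from $r=0$ must meet $\{t=t_0\}$. If $I=(0,1]$ and the component meets $r=1$, this holds because $u^s(1,\cdot)$ is constant. In all other cases a component that misses $\{t=t_0\}$ is excluded by Lemma~\ref{lemMP}, with $z=|u^s-b|$, $P=e^{Ct}$ and $K=0$.

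The component of $(r^+(t_1),t_1)$ stays away from $r=0$. So it contains a simple arc through the interior of $\Sigma$ from this point to a point $(\rho_s^+,t_0)$. The component of $(r^-(t_1),t_1)$ lies to the right of that arc, and thus also stays away from $r=0$. It contains such an arc to a point $(\rho_s^-,t_0)$ with $\rho_s^->\rho_s^+$. Adding the curves $r^\pm$, we obtain arcs $\Gamma_s^\pm$ from $(\rho_s^\pm,t_0)$ to $(0,T_s)$ with $u^s>b$ on $\Gamma_s^+$ and $u^s<b$ on $\Gamma_s^-$.

Let $s'>s$ be a second such parameter, with $t_0<T_{s'}$. On $\Gamma_{s'}^-$ we have $u^s\le u^{s'}<b$, so $\Gamma_s^+$ does not meet $\Gamma_{s'}^-$. Together with segments of the lines $r=0$ and $t=t_0$, the arc $\Gamma_{s'}^-$ bounds a region contained in $\{t<T_{s'}\}$. By Lemma~\ref{lemstrict} the arc $\Gamma_s^+$ reaches times larger than $T_{s'}$, so it lies outside this region. Hence
\begin{equation}\label{order}
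 \rho_{s'}^+<\rho_{s'}^-<\rho_s^+<\rho_s^- .
\end{equation}
With $t_0=0$ we have assigned disjoint intervals $(\rho_s^+,\rho_s^-)$ to the parameters $s$. This proves countability.

Now let $I=(0,1]$, let the family be continuous, and assume that a strictly monotone sequence of such parameters $s_j$ converges to $s_*$. By Lemma~\ref{lemzero} we can choose $t_0\in(0,T_{s_*})$ such that all zeros of $u^{s_*}(\cdot,t_0)-b$ in $(0,1]$ are simple. For large $j$ we have $T_{s_j}>t_0$. By \eqref{order} the points $\rho_{s_j}^\pm$ converge to a common limit $r_*$. If $s<s'$ are neighbors in the sequence, then $u^{s'}(\cdot,t_0)-b$ has the signs $+,-,+$ at $\rho_{s'}^+,\rho_{s'}^-,\rho_s^+$. By continuous dependence, $r_*$ is a multiple zero of $u^{s_*}(\cdot,t_0)-b$. This is a contradiction.

Finally let $u_0\in\mathcal B$, say with a positive profile, and take a nonnegative $\chi\in C_c^\infty(0,1)$, $\chi\not\equiv0$. By Lemma~\ref{lemstrict} we have $u_0+s\chi\in\mathcal B$ for all $s>0$. All but countably many of these data lie in $\mathcal B_1$. This proves density. Openness is Lemma~\ref{lemopen}.
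\end{proof}

For example, take $I=(0,1]$ and a nonnegative $u_0\not\equiv0$. Apart from a locally finite set of amplitudes $s$, the solution with data $su_0$ is global or blows up with profile $\pm F_1$. The perturbation used for density is smooth and has compact support, so density also holds for smooth data with fixed boundary values.

\section{Continuation beyond generic blow up}\label{seccont}
Let $T<\infty$. A \emph{continuation} of $u$ is a bounded classical solution $\tilde u$ of the differential equation on $I\times(0,T+\delta]$, $\delta>0$, that equals $u$ for $t<T$ and keeps the boundary value at $r=1$ if $I=(0,1]$. We impose no condition at $r=0$ and no energy inequality.

\begin{theorem}\label{thmcont}
Let $u$ blow up with profile $F_1$. Then a continuation exists, and any two continuations coincide on some interval $[T,T+\delta]$, $\delta>0$. For small $t-T>0$ the function $2b-\tilde u$ is a regular solution, and
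\begin{equation}\label{after}
 \|r^{-\gamma}(2b-\tilde u(\cdot,t))\|_\infty\le C(t-T)^{-\gamma/2}.
\end{equation}
For $t\downarrow T$ the function $\tilde u(y\sqrt{t-T},t)$ converges locally uniformly to the profile of a forward self-similar solution with constant initial value $F_1(\infty)$.
\end{theorem}

\begin{proof}
For existence we solve the equation on $I\cap\{r>\varepsilon\}$ for $t\ge T$, with initial value $u(\cdot,T)$ and boundary value $u(\varepsilon,T)$. These solutions are uniformly bounded. By local parabolic estimates a subsequence converges to a continuation as $\varepsilon\downarrow0$.

Let $\tilde u$ be any continuation. By Theorems~\ref{thmshr} and~\ref{thmrate} and Lemma~\ref{lemB} there is a small $\rho>0$ with $b_*<u(\cdot,T)<2b$ on $(0,\rho]$. We decrease $\delta$ such that $0<\tilde u(\rho,t)<2b$ on $[T,T+\delta]$ and $Y_B\sqrt\delta\le\rho$.

\emph{Step 1: $\tilde u$ stays between the poles.} We sweep with the solution $S$ from Lemma~\ref{lemsteady}. Consider the set of $\lambda>0$ for which $S(r/\lambda)<\tilde u(r,t)$ at all points of $(0,\rho]\times[T,T+\delta]$ with $r>\lambda r_0$. Since $\tilde u$ is bounded and $S\to-\infty$ at $r_0$, this set is open and contains all large $\lambda$. The two functions cannot touch at $t=T$ or $r=\rho$, where $S<0<\tilde u$. By the strong maximum principle they cannot touch elsewhere. So the set is also closed in $(0,\infty)$. Letting $\lambda\downarrow0$ we get $\tilde u\ge0$ for $r\le\rho$. The same argument for $2b-\tilde u$ gives $\tilde u\le2b$ there.

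\emph{Step 2: $\tilde u$ stays above the equator.} Let $T'\in(T,T+\delta]$ and put $z:=B(r/\sqrt{T'-t})-\tilde u$ on $\{0<r<Y_B\sqrt{T'-t},\ T<t<T'\}$. By Step 1 and the choice of $\rho$ we have $\limsup z\le0$ on the parabolic boundary, including $r=0$. Where $z>0$ we have $0\le\tilde u<B$. Since $B(0)=0$ and $f'(0)>0$, the coefficient in the linear equation for $z$ is bounded above on $\{z>0,\ t\le T''\}$ for each $T''<T'$. Lemma~\ref{lemMP} with $P=e^{Ct}$ gives $z\le0$.

Let $B(y_*)=b_*$. For given $(r,t)$ we choose $T'=t+r^2/y_*^2$. After decreasing $\rho$ and $\delta$ we obtain
\begin{equation}\label{upper}
 b<b_*\le\tilde u\le2b\qquad\text{on }(0,\rho]\times[T,T+\delta],
\end{equation}
and we may assume $\sqrt\delta\le\rho$.

\emph{Step 3: regularity.} Here we use the power weights of \cite{NR}. The function $w:=2b-\tilde u$ solves $\cP w=0$, where $\cP:=\partial_t-\Delta_m+r^{-2}f(w)/w$. By \eqref{upper} we have $0\le w\le2b-b_*<b$ and thus $f(w)/w\ge c_0>0$ for $r\le\rho$. With $y:=r/\sqrt{t-T}$,
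\begin{equation}\label{power}
 r^2\,\cP y^\alpha=\Big(\frac{f(w)}{w}-\alpha(\alpha+m-2)-\frac\alpha2y^2\Big)y^\alpha .
\end{equation}
For a small $\alpha\in(0,1]$ this is nonnegative on $\{y<1\}$. Also $\cP r^{2-m}\ge0$. Lemma~\ref{lemMP} with $P=by^\alpha+\varepsilon r^{2-m}$ and $\varepsilon\downarrow0$ gives $w\le by^\alpha$ on $\{y<1\}$.

Therefore $f(w)/w\ge f'(0)-Cy^\alpha$. From \eqref{power} and $f'(0)=\gamma(\gamma+m-2)$ we get
\[
 r^2\,\cP\big(y^\gamma-y^{\gamma+\alpha/2}\big)\ge c\,y^{\gamma+\alpha/2}-Cy^{\gamma+\alpha}\ge0\qquad\text{for } y\le\eta,
\]
if $\eta\in(0,1)$ is small. A second application of Lemma~\ref{lemMP}, again with the extra term $\varepsilon r^{2-m}$, yields $w\le Cy^\gamma$ for $y\le\eta$. As $w$ is bounded, \eqref{after} follows. For $t>T$ the function $r^{-\gamma}w$ is thus a locally bounded solution of \eqref{Veq} off the origin of $\R^{m+2\gamma}$. The singularity is removable, so $w$ is regular.

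\emph{Step 4: uniqueness.} Let $\tilde u_1,\tilde u_2$ be continuations that both satisfy \eqref{upper}, and put $h_i:=\tilde u_i-b$. Then $z:=h_1-h_2$ solves $\cP z=0$, where now $\cP:=\partial_t-\Delta_m-c/r^2$ and
\[
 c=g(h_1)+h_2\,\frac{g(h_1)-g(h_2)}{h_1-h_2}.
\]
The quotient is read as $g'(h_1)$ if $h_1=h_2$. The function $c$ is bounded. By \eqref{gmon} and \eqref{upper} we have $c\le g(h_1)-c_1$ for $r\le\rho$, with $c_1>0$. As in Section~\ref{secshr} we use the distance to the equator as a weight. Since $\partial_th_1=\Delta_mh_1+r^{-2}g(h_1)h_1$,
\[
 \cP(h_1r^{-\beta})=r^{-\beta-2}\big[(g(h_1)-c)h_1+2\beta r\,\partial_rh_1+\beta(m-2-\beta)h_1\big].
\]
By \eqref{interior} and \eqref{upper} this is nonnegative for $r\le\rho$ if $\beta>0$ is small. Let $\chi$ be a cutoff function that equals $1$ on $(0,\rho/2]$ and $0$ for $r\ge\rho$. For large $C$ the function $P:=e^{Ct}(\chi h_1r^{-\beta}+1-\chi)$ is a positive supersolution on $I\times[T,T+\delta]$. We have $z/P\to0$ for $r\downarrow0$, and $z=0$ on the rest of the parabolic boundary. Lemma~\ref{lemMP}, applied to $z$ and $-z$, gives $z\equiv0$.

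\emph{Step 5: self-similar limit.} For $\lambda\downarrow0$, subsequences of $\tilde u(\lambda r,T+\lambda^2\tau)$ converge to solutions on $(0,\infty)\times[0,\infty)$. Each limit takes values in $[b_*,2b]$, satisfies the bound in \eqref{interior} everywhere and has the initial value $F_1(\infty)$. By the argument of Step 4 there is only one such solution. So the whole family converges, and the limit is invariant under parabolic scaling. By \eqref{after} the convergence is uniform near $y=0$ as well.
\end{proof}

For the HMHF, Theorem~\ref{thmcont} says that at a generic singularity the image of the origin jumps to the opposite pole. The decisive inequality is $b_*<F_1(\infty)$ from Lemma~\ref{lemB}. It keeps every continuation away from the equator, which is the source of the non-uniqueness in \cite{GR,GGM}. All our statements are within the equivariant class and for flat domains. We do not treat perturbations that break the symmetry, or continuation after a blow up with profile $F_n$, $n\ge2$.

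\end{document}
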